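\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\setlist[enumerate]{label=(\thelemma.\arabic*), leftmargin=*}

\title{Singular Sets of Scalar Minimizers with Standard Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that convexity and standard growth do not force scalar minimizers of $\int G(\nabla w)$ to be locally Lipschitz. In every dimension $n\geq 4$ there is a real-analytic Lagrangian, with positive definite Hessian and uniformly as close as we please to $|z|^2/2$, which has a bounded minimizer that is not locally Lipschitz. If the Lagrangian is allowed corners, the cross-section of the singular set can be any compact nowhere dense subset of $\R^3$. In the plane there are no such examples.
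\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^n$ be open. We study real-valued minimizers of
\begin{equation}\label{problem}
\int_\Omega G(\nabla w(x))\,dx,
\end{equation}
where the \emph{Lagrangian} $G\colon\R^n\to\R$ is convex and has \emph{standard growth}: for some $p>1$ and $c,C>0$,
\begin{equation}\label{growth}
c|z|^p-C\leq G(z)\leq C(1+|z|^p)\quad\text{for all }z\in\R^n .
\end{equation}
A \emph{minimizer} is a function $w\in W^{1,p}(\Omega)$ which minimizes~\eqref{problem} over $w+W^{1,p}_0(\Omega)$. Its \emph{singular set} consists of the points of $\Omega$ having no neighbourhood on which $w$ is Lipschitz. If $G$ is analytic and $D^2G>0$, the solution of Hilbert's nineteenth problem by De Giorgi~\cite{DG} and Nash~\cite{Nash} shows that $w$ is analytic off this set. Giaquinta and Giusti~\cite{GG} proved that~\eqref{growth} alone makes $w$ locally H\"older continuous.

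The singular set is known to be empty under various further hypotheses. One may restrict the boundary values, by the bounded slope condition~\cite{Giusti} or by Clarke's one-sided version of it~\cite{Clarke}. Alternatively one may restrict the convexity of $G$. Chipot and Evans~\cite{CE} assume that $D^2G$ has a positive definite limit at infinity. Fonseca and Fusco~\cite{FF} assume uniform convexity, but no differentiability. Marcellini~\cite{Marcellini} and Bella and Sch\"affner~\cite{BS} let the ratio of the eigenvalues of $D^2G$ grow like a small power of $|z|$. Some Lagrangians which degenerate on unbounded sets, notably the orthotropic ones, have been treated by using their special form~\cite{BBJ,BB}.

The singular minimizers known to us all leave this setting in some way. Those of Giaquinta~\cite{Giaquinta} and Marcellini~\cite{Marcellini} are unbounded, and their Lagrangians grow at different rates in different directions. The Lagrangians of Fonseca, Mal\'y and Mingione~\cite{FMM} depend on $x$, and those of Gmeineder~\cite{Gmeineder} have linear growth. The minimizers of \v Sver\'ak and Yan~\cite{SY} are vector-valued, as are those of Scheven and Schmidt~\cite{SS}, whose singular sets have positive measure. Mooney's scalar example~\cite{Mooney} fails to be $C^1$, but it is Lipschitz.

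The basic question has therefore, to our knowledge, remained open: \emph{is every scalar minimizer of a convex Lagrangian with standard growth locally Lipschitz?} We show that the answer is no, even for analytic Lagrangians with positive definite Hessian.

\begin{theorem}\label{main}
Let $n\geq4$ and $\alpha>0$. There exist a real-analytic $G\colon\R^n\to\R$, a bounded convex domain $\Omega\subseteq\R^n$, and a bounded $w\in W^{1,2}(\Omega)$ such that
\begin{itemize}
\item $D^2G(z)>0$ and $\bigl|G(z)-|z|^2/2\bigr|\leq\alpha$ for all $z\in\R^n$;
\item $w$ is the only minimizer of~\eqref{problem} with its boundary values; and
\item the singular set of $w$ contains a cube of dimension $n-3$.
\end{itemize}
\end{theorem}

By~\cite{FF}, such a $G$ cannot be uniformly convex. If we give up smoothness of the Lagrangian, we can prescribe the singular set exactly, and it may have positive measure.

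\begin{theorem}\label{prescribed}
Let $n\geq4$. There is a convex $F\colon\R^n\to\R$, with $\bigl|F(z)-|z|^2/2\bigr|\leq1$, which has the following property. Let $O\subseteq\R^3$ be bounded and open, and let $E\subseteq O$ be compact and nowhere dense. Then on $O\times(-1,1)^{n-3}$ there is a continuous minimizer for $F$, unique with its boundary values, whose singular set is exactly $E\times(-1,1)^{n-3}$ and which is $C^\infty$ elsewhere.
\end{theorem}

Some restriction on the dimension is necessary, as the next result shows. We leave the case $n=3$ undecided.

\begin{theorem}\label{plane}
If $n=2$ and $G$ is convex and satisfies~\eqref{growth}, then every minimizer of~\eqref{problem} is locally Lipschitz.
\end{theorem}

We follow the scheme by which Gratwick~\cite{Gratwick}, building on Cs\"ornyei et al.~\cite{CKOPW}, prescribed singular sets for problems in one variable. There the minimizer is written down directly, its slope being raised in steps on a nested sequence of small sets. A calibration is steepened on the same sets, and is fitted to the minimizer by a Lagrangian with rounded corners.

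That Lagrangian may depend on the position, whereas ours depends only on the gradient. Our calibration is a divergence-free field which must be a subgradient of one convex function. To steepen it we have to concentrate its flux, and the new step is to do so along the rulings of a family of hyperboloids (Lemma~\ref{step}). This takes three variables, and a fourth absorbs the errors. A quantitative comparison principle (Lemma~\ref{stable}) then shows that the singularity survives when the corners are rounded.

\begin{notation}
We write $|A|$ for the Lebesgue measure of a set $A$, $g_+$ for $\max\{g,0\}$, and $\partial f$ for the subdifferential of a convex function $f$. Balls are open, and $\frac12B$ is the ball concentric with $B$ of half the radius. A \emph{cut-off} is a compactly supported $C^\infty$ function with values in $[0,1]$. Except in the proof of Theorem~\ref{plane}, $n\geq4$ is fixed. For $O\subseteq\R^3$ we put $T(O)=O\times(-1,1)^{n-3}$, and we regard functions on $O$ also as functions on $T(O)$.
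\end{notation}

\section{Calibration}

We begin with the Lagrangian with corners. For $k\geq0$ put $\delta_k=2^{-k-1}$, and define
\[
a_0=\tfrac13,\quad b_0=1,\quad a_{k+1}=(1+\delta_k)a_k,\quad b_{k+1}=(1-\delta_k)b_k .
\]
All the $a_k$ and $b_k$ lie in $[\frac14,1]$. On $\R^3$ let
\[
f_k(z)=\tfrac12(a_kz_1^2+b_kz_2^2)+kz_3-\tfrac12k^2,\qquad f=\max_{k\geq0}f_k,
\]
and on $\R^n$ let
\begin{equation}\label{F}
F(z)=\max\bigl\{\,f(z_1,z_2,z_3)+|z_4|,\ \tfrac12|z|^2-1\,\bigr\}.
\end{equation}
Then $F$ is convex, and since $f_k(z)\leq\frac12|z|^2$,
\begin{equation}\label{Fbounds}
\tfrac12|z|^2-1\leq F(z)\leq\tfrac12|z|^2+\tfrac12 .
\end{equation}
We record that
\begin{equation}\label{difference}
f_{k+1}(z)-f_k(z)=z_3-k-\tfrac12+\tfrac12\delta_k(a_kz_1^2-b_kz_2^2).
\end{equation}
Applying this to every index, we see that if $|(z_1,z_2)|\leq\frac14$, then
\begin{equation}\label{active}
f(z)=\begin{cases}
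f_k(z)&\text{when }|z_3-k|\leq\frac14,\\
\max\{f_k(z),f_{k+1}(z)\}&\text{when }k-\frac14\leq z_3\leq k+\frac54.
\end{cases}
\end{equation}

Let $O\subseteq\R^3$ be open, $u\in W^{1,2}(O)$ and $\sigma\in L^2(O;\R^3)$. We call $(u,\sigma)$ a \emph{calibrated pair} on $O$ if the distribution $\dv\sigma$ is a function and, almost everywhere,
\[
|(\partial_1u,\partial_2u)|\leq1,\qquad \partial_3u\geq-\tfrac12,\qquad \sigma\in\partial f(\nabla u),\qquad |\dv\sigma|\leq1 .
\]
The term $|z_4|$ in~\eqref{F} is what allows us to tolerate a non-zero divergence.

\begin{lemma}\label{calibration}
Let $(u,\sigma)$ be a calibrated pair on a bounded open set $O$. On $T(O)$ define
\[
\Sigma=(\sigma,\,-x_4\dv\sigma,\,0,\dots,0),\qquad
\mathscr E(x,z)=F(z)-F(\nabla u(x))-\Sigma(x)\cdot(z-\nabla u(x)).
\]
Then $\dv\Sigma=0$, and for almost every $x$ and all $z\in\R^n$,
\begin{enumerate}
\item $\mathscr E(x,z)\geq\frac18(z_1-\partial_1u(x))^2$; and\label{E1}
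\item $\mathscr E(x,z)\geq|z-\nabla u(x)|-6$.\label{E2}
\end{enumerate}
In particular, $u$ is the only minimizer for $F$ on $T(O)$ with its boundary values.
\end{lemma}

\begin{proof}
That $\dv\Sigma=0$ is immediate. Fix $x$, and write $\zeta=\nabla u(x)$, so that $\zeta_i=0$ for $i\geq4$. Taking $k\geq0$ with $|\zeta_3-k|\leq\frac12$ gives
\[
f(\zeta_1,\zeta_2,\zeta_3)\geq\tfrac12\zeta_3^2-\tfrac18\geq\tfrac12|\zeta|^2-\tfrac58 .
\]
So at $\zeta$ the maximum in~\eqref{F} is attained by the first entry. Now~\ref{E1} follows, because $f(z)-\frac18z_1^2$ is convex and $|z_4|\geq\Sigma_4z_4$.

Putting $z=\Sigma$ in the inequality $\mathscr E\geq0$ and using~\eqref{Fbounds}, we get $|\Sigma-\zeta|^2\leq3$. Hence, by~\eqref{Fbounds} again,
\[
\mathscr E(x,z)\geq\tfrac12|z-\zeta|^2-2|z-\zeta|-\tfrac32\geq|z-\zeta|-6 .
\]
Finally, if $g\in W_0^{1,2}(T(O))$, then $\int\Sigma\cdot\nabla g=0$, and so
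\[
\int F(\nabla u+\nabla g)-\int F(\nabla u)\geq\frac18\int(\partial_1g)^2 .
\]
The right-hand side is positive unless $g=0$.
\end{proof}

Calibrated functions also serve as barriers for other Lagrangians. It is essential in the next lemma that $G$ need be very close to $F$ only near the gradients of the barrier.

\begin{lemma}\label{stable}
Let $(u,\sigma)$ be a calibrated pair on an open subset $O$ of the unit ball, and let $0<\epsilon\leq1$. Let $G\colon\R^n\to\R$ be continuous, and suppose that
\begin{enumerate}
\item $|G-F|\leq1$ on $\R^n$; and\label{G1}
\item for almost every $x$, $|G(z)-F(z)|\leq\epsilon$ whenever $|z-\nabla u(x)|\leq10$.\label{G2}
\end{enumerate}
Let $w$ be a minimizer for $G$ on $T(O)$. If $(w-u)_+\in W^{1,2}_0(T(O))$, then almost everywhere
\[
w-u\leq20(n+1)\,\epsilon^{1/(2n)} .
\]
The same statement holds with $u-w$ in place of $w-u$.
\end{lemma}

\begin{proof}
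We use Stampacchia's method of level sets. First note that
\[
G(z)-G(\nabla u)-\Sigma\cdot(z-\nabla u)\geq\tfrac12\mathscr E(x,z)-2\epsilon .
\]
If $|z-\nabla u|\leq10$ this follows from~\ref{G2}. Otherwise $\mathscr E\geq4$ by~\ref{E2}, and it follows from~\ref{G1}.

Let $m\geq0$, $g=(w-u-m)_+$ and $A_m=\{g>0\}$. We compare $w$ with $w-g$ and use $\int\Sigma\cdot\nabla g=0$, to obtain
\[
\int_{A_m}\mathscr E(x,\nabla w)\,dx\leq4\epsilon|A_m| .
\]
By~\ref{E1} and~\ref{E2}, it follows that $\int|\partial_1g|\leq(32\epsilon)^{1/2}|A_m|$ and $\int|\nabla g|\leq10|A_m|$. The inequalities of H\"older and Gagliardo now give
\[
\Phi(m):=\int g\leq|A_m|^{1/n}\prod_{i=1}^n\Bigl(\int|\partial_ig|\Bigr)^{1/n}\leq\kappa|A_m|^{1+1/n},
\qquad\kappa=10\epsilon^{1/(2n)} .
\]
Since $\Phi'(m)=-|A_m|$ almost everywhere, the function $\Phi^{1/(n+1)}$ decreases at rate at least $\kappa^{-n/(n+1)}/(n+1)$ while it is positive. Its initial value is at most $\kappa^{1/(n+1)}|A_0|^{1/n}$, so it vanishes for $m\geq(n+1)\kappa|A_0|^{1/n}$. This is the claim, as $|A_0|\leq2^n$. For the second statement take $g=(u-w-m)_+$ and compare $w$ with $w+g$.
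\end{proof}

\section{Construction of the minimizer}

Write points of $\R^3$ as $(y,t)$, and identify $y=(y_1,y_2)$ with $y_1+iy_2\in\mathbb C$. Starting from $\nabla u=\sigma=(0,0,k)$, we wish to reach $\nabla u=\sigma=(0,0,k+1)$ on a smaller set. The component $\sigma_3=k+s$ can take intermediate values only where $\nabla u$ lies on the corner $\{f_k=f_{k+1}\}$. There $u$ solves a Hamilton--Jacobi equation, and $s$ behaves like a density carried by its characteristics. By~\eqref{difference} the Hamiltonian is indefinite. The characteristics can therefore converge, twist past one another and separate again, so that a very small density becomes equal to one at the neck.

To localize this picture we use the device behind the classical examples of functions with bounded Laplacian and unbounded Hessian. For any $\gamma,R>0$ there is a cut-off $\xi$ on $\R^2$, equal to $1$ near the origin, such that
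\begin{equation}\label{logcut}
\operatorname{supp}\xi\subseteq\{|y|<R\},\qquad |y||\nabla\xi|+|y|^2|D^2\xi|\leq\gamma .
\end{equation}
Indeed, take $\xi(y)=\xi_0(N^{-1}\log(R/|y|))$ with $N$ large, where $\xi_0$ increases smoothly from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$.

\begin{lemma}\label{step}
Let $0<\delta<1$ and $H(p)=\frac\delta2(p_1^2-p_2^2)$. Let $O\subseteq\R^3$ be open and non-empty, and let $\epsilon>0$. Then there exist $v,s\in C_c^\infty(O)$ with $0\leq s\leq1$ such that, writing
\[
\Gamma[v]=v_t+H(\nabla_yv)-\tfrac12,
\]
we have
\begin{enumerate}
\item $|\nabla_yv|\leq\epsilon$ and $-\epsilon\leq v_t\leq1+\epsilon$;\label{s1}
\item $\Gamma[v]\leq0$ where $s<1$, and $\Gamma[v]\geq0$ where $s>0$;\label{s2}
\item $\bigl|\Delta_yv+s_t+\dv_y\bigl(s\,\nabla H(\nabla_yv)\bigr)\bigr|\leq\epsilon$; and\label{s3}
\item $\nabla_yv=0$, $v_t=1$ and $s=1$ on some ball.\label{s4}
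\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $\nabla$, $D^2$, $\Delta$ and $\dv$ act on $y$ only. We may suppose that $\epsilon\leq\frac1{100}$, and it is enough to obtain~\ref{s1} and~\ref{s3} with $5\epsilon$ in place of $\epsilon$. After a translation, $O$ contains $\{|y|\leq2d,\ |t|\leq d\}$ for some $0<d<1$. The main parameters will be chosen in the order $\ell,\lambda,\gamma,R,r,\rho,\eta$.

\smallskip
\emph{Step 1: reaching the corner.}
For $0<r<d/2$ there is a smooth radial function $m\colon\R^2\to[0,1]$, non-decreasing in $|y|$, such that
\[
m=0\ \text{ if }|y|\leq r,\qquad m=|y|^2\ \text{ if }2r\leq|y|\leq d,\qquad m=1\ \text{ if }|y|\geq2d .
\]
Taking $m(y)=r^2\mu(|y|/r)$ for $|y|\leq2r$, with a fixed profile $\mu$, we can keep $D^2m$ bounded independently of $r$. Since $m\geq0$, there is then $C\geq1$, independent of $r$, with
\[
|\Delta m|\leq C,\qquad|\nabla m|^2\leq Cm .
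\]
Fix $\ell>0$ so small that $C\ell\leq\epsilon$, that $3\ell<d$, and that there is an odd function $a\in C_c^\infty(-d,d)$ with $|a|\leq\ell$ and
\[
a'=\tfrac12\ \text{ if }|t|\leq\ell,\qquad 0\leq a'\leq\tfrac12\ \text{ if }|t|\leq2\ell,\qquad-\epsilon\leq a'\leq0\ \text{ if }|t|\geq2\ell .
\]
Put $v^0=a(t)(1-m(y))$. Whatever the value of $r$,
\begin{equation}\label{v0}
|\nabla v^0|\leq\epsilon,\qquad|\Delta v^0|\leq\epsilon,\qquad H(\nabla v^0)\leq\tfrac18m .
\end{equation}
Fix also a cut-off $\beta(t)$, supported in $(-3\ell,3\ell)$ and equal to $1$ on $[-2\ell,2\ell]$.

\smallskip
\emph{Step 2: the twisting solution.}
For $\lambda\geq0$ let
\[
q_\lambda(y,t)=\tfrac12\operatorname{Re}\bigl(h(t)y^2\bigr),\qquad h(t)=\frac{\lambda}{\delta(\lambda t+i)} .
\]
This is smooth in $(\lambda,y,t)$, and $q_0=0$. Since $\partial_1q_\lambda-i\partial_2q_\lambda=hy$ and $h'=-\delta h^2$,
\begin{equation}\label{q}
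\Delta q_\lambda=0,\qquad\partial_tq_\lambda+H(\nabla q_\lambda)=0,\qquad\nabla H(\nabla q_\lambda)=\frac{\lambda y}{\lambda t+i}.
\end{equation}
The last field has divergence $2\lambda^2t/(1+\lambda^2t^2)$, and $y/(\lambda t+i)$ is constant along its trajectories.

We claim that for $\lambda$ large there is a cut-off $\theta(t)$, supported in $(-\ell,\ell)$ and equal to $1$ on some interval $[-\tau,\tau]$, such that
\begin{equation}\label{theta}
\Bigl|\theta'+\frac{2\lambda^2t}{1+\lambda^2t^2}\,\theta\Bigr|\leq\epsilon .
\end{equation}
Let $\kappa$ be a fixed cut-off, supported in $(-\ell,\ell)$ and equal to $1$ on $[-\ell/2,\ell/2]$. For $\theta_0=\kappa/(1+\lambda^2t^2)$ the left-hand side of~\eqref{theta} equals $|\kappa'|/(1+\lambda^2t^2)$, which is at most $\epsilon/2$ for large $\lambda$. Since $\theta_0(0)=1$ and $\theta_0'(0)=0$, the cut-off $\theta_0(t)+(1-\theta_0(t))\kappa(Nt)$ tends to $\theta_0$ in $C^1$ as $N\to\infty$. This proves the claim. We fix $\lambda$, $\theta$ and $\tau$.

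\smallskip
\emph{Step 3: localization.}
Let $\xi$ be as in~\eqref{logcut}, with $\gamma\leq1$ and $R<d$. Put $\Lambda(y)=\lambda\xi(y)$ and
\[
v^1(y,t)=q_{\Lambda(y)}(y,t).
\]
We write $\nabla q_\Lambda$ for the gradient taken with the parameter frozen. By the chain rule, for $|t|\leq3\ell$,
\begin{gather*}
|v^1|+|v^1_t|\leq K|y|^2,\qquad|\nabla v^1|+|\nabla q_\Lambda|\leq K|y|,\\
|\nabla v^1-\nabla q_\Lambda|\leq K\gamma|y|,\qquad|\Delta v^1|\leq K\gamma,
\end{gather*}
where $K$ does not depend on $\gamma$ or $R$. Fix $\gamma$ with $(K^2+2K)\gamma\leq\epsilon$. Next fix $R$ so small that $|\nabla(\beta v^1)|\leq\epsilon$ and $|(\beta v^1)_t|\leq\epsilon$. Then fix $r$ so small that $\xi=1$ for $|y|\leq2r$.

We claim that
\begin{equation}\label{below}
\Gamma[v^0+v^1]\leq0\quad\text{for }|t|\leq2\ell .
\end{equation}
Since $v_t^1=-H(\nabla q_\Lambda)$ and $H$ is quadratic,
\[
\Gamma[v^0+v^1]=\bigl(a'(1-m)-\tfrac12\bigr)+H(\nabla v^0)-a\,\nabla H(\nabla q_\Lambda)\cdot\nabla m+e,
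\]
where
\[
e=H(\nabla v^1)-H(\nabla q_\Lambda)-a\,\nabla H(\nabla v^1-\nabla q_\Lambda)\cdot\nabla m .
\]
The first two terms add up to at most $-\frac38m$, by~\eqref{v0}. The third is non-positive, because $\nabla m$ is a non-negative multiple of $y$, while $ta(t)\geq0$ and
\[
\nabla H(\nabla q_\Lambda)\cdot y=\frac{\Lambda^2t}{1+\Lambda^2t^2}|y|^2 .
\]
The error $e$ vanishes unless $2r\leq|y|\leq R$, and there $|e|\leq(K^2+2K)\gamma|y|^2\leq\epsilon m$. This proves~\eqref{below}.

Choose $\rho>0$ so small that the tube
\[
Z=\{(y,t):|y|\leq2\rho|\lambda t+i|,\ |t|\leq3\ell\}
\]
lies in $\{|y|<r\}$, where $v^0+v^1=a+q_\lambda$. Let $\chi$ be a cut-off on $\R^2$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$, and define
\[
s(y,t)=\theta(t)\,\chi\Bigl(\frac{y}{\rho(\lambda t+i)}\Bigr).
\]
Then $s$ is supported in $Z\cap\{|t|<\ell\}$, and $s=1$ when $|y|\leq\rho$ and $|t|\leq\tau$. By~\eqref{q} and~\eqref{theta},
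\begin{equation}\label{transport}
\bigl|s_t+\dv\bigl(s\nabla H(\nabla q_\lambda)\bigr)\bigr|\leq\epsilon .
\end{equation}

\smallskip
\emph{Step 4: crossing the corner.}
Let $j(y)=\chi(2y/\rho)$. For $0<\eta<\tau$, choose $g\in C_c^\infty(-\eta,\eta)$ with $0\leq g\leq\frac12$ and $g=\frac12$ near $0$. Note that $g(t)j(y)=0$ wherever $s<1$. We solve
\[
\tilde q_t+H(\nabla\tilde q)=g(t)j(y)\quad\text{for }|t|\leq3\ell,\qquad\tilde q=q_\lambda\quad\text{at }t=-3\ell,
\]
by means of the characteristic system $\dot y=\nabla H(p)$, $\dot p=g(t)\nabla j(y)$.

The characteristics of $q_\lambda$ outside $Z$ never meet the support of $j$, so they are unaffected. As $\eta\to0$ we have $\int|g|\to0$. Gronwall's inequality then shows that $(y(t),p(t))$, as a function of $y(-3\ell)$, converges in $C^1$ to its unperturbed value, uniformly in $t$. The unperturbed map $y(-3\ell)\mapsto y(t)$ is a linear isomorphism, so for small $\eta$ the perturbed map is a diffeomorphism of $\R^2$ for every $|t|\leq 3\ell$.

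Hence a smooth solution $\tilde q$ exists. The difference $v^2=\tilde q-q_\lambda$ vanishes off $Z$, and
\begin{equation}\label{v2}
v^2,\quad\nabla v^2,\quad D^2v^2,\quad v^2_t-gj\quad\text{tend to $0$ uniformly as }\eta\to0 .
\end{equation}
The characteristics near the axis $y=0$ stay in the region where $j=1$. Thus $v^2=\int_{-\infty}^tg$ near that axis.

Now define
\[
v=v^0+\beta\,(v^1+v^2)\in C_c^\infty(O).
\]
For small $\eta$, conditions~\ref{s1} and~\ref{s3} hold with $5\epsilon$, by~\eqref{v0}, the bounds on $v^1$, \eqref{transport} and~\eqref{v2}. We check~\ref{s2} in three regions.
\begin{itemize}
\item If $|t|\geq2\ell$, then $s=0$, $v_t\leq2\epsilon$ and $|\nabla v|\leq3\epsilon$, so $\Gamma[v]<0$.
\item If $|t|\leq2\ell$ and $(y,t)\notin Z$, then $s=0$ and~\eqref{below} applies.
\item If $|t|\leq2\ell$ and $(y,t)\in Z$, then $\Gamma[v]=a'-\frac12+gj$. Where $s<1$ we have $gj=0$, so $\Gamma[v]\leq0$. Where $s>0$ we have $a'=\frac12$, so $\Gamma[v]\geq0$.
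\end{itemize}

\smallskip
\emph{Step 5: flattening.}
On some cylinder $\{|y|<R',\ |t|<\tau'\}$ we now have $s=1$ and $v=t+q_\lambda+\text{const}$. There the expression inside the modulus in~\ref{s3} is $Lv$, where $L=(1+\delta)\partial_1^2+(1-\delta)\partial_2^2$. Also $|Lq_\lambda|\leq\epsilon$ there, by~\eqref{transport}.

Fix a cut-off $\tilde\kappa(t)$, supported in $(-\tau',\tau')$ and equal to $1$ near $0$. Let $\tilde\xi$ be as in~\eqref{logcut}, with parameters $\tilde\gamma$ and $\tilde R<R'$, and replace $v$ by $v-\tilde\kappa\tilde\xi q_\lambda$. On the cylinder,
\[
Lv=(1-\tilde\kappa\tilde\xi)Lq_\lambda+O(\tilde\gamma),
\]
and on the support of the correction, $\nabla v=O(\tilde R)$ and $v_t=1+O(\tilde R^2)$. So~\ref{s1}--\ref{s3} persist if $\tilde\gamma$ and $\tilde R$ are small, and~\ref{s4} now holds near the origin.
\end{proof}

Iterating the lemma gives the nested sets, the functions and their calibrations together.

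\begin{lemma}\label{cascade}
Let $B_0\subseteq\R^3$ be a ball. There exist balls $B_k$ and $C^\infty$ calibrated pairs $(u_k,\sigma_k)$ on $\R^3$, with $u_0=0$ and $\sigma_0=0$, such that for all $k\geq0$,
\begin{enumerate}
\item $B_{k+1}\subseteq\frac12B_k$;\label{c1}
\item $\nabla u_k=\sigma_k=(0,0,k)$ on $B_k$;\label{c2}
\item $u_{k+1}=u_k$ and $\sigma_{k+1}=\sigma_k$ off $\frac12B_k$;\label{c3}
\item $|\nabla u_{k+1}-\nabla u_k|\leq2$ and $|\sigma_{k+1}-\sigma_k|\leq2$; and\label{c4}
\item $\partial_3u_{k+1}\geq k-\frac14$ on $B_k$.\label{c5}
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(0,0)$ is calibrated, by~\eqref{active}. Suppose that $B_k$, $u_k$ and $\sigma_k$ have been defined. Use the coordinates
\[
y_1=x_1/\sqrt{a_k},\qquad y_2=x_2/\sqrt{b_k},\qquad t=x_3,
\]
and apply Lemma~\ref{step} in $\frac12B_k$, with $\delta=\delta_k$ and $\epsilon=\frac18$. Put $u_{k+1}=u_k+v$. Let $\sigma_{k+1}=\sigma_k$ off $B_k$, and
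\[
\sigma_{k+1}=(1-s)\nabla f_k(\nabla u_{k+1})+s\nabla f_{k+1}(\nabla u_{k+1})\quad\text{on }B_k .
\]
This agrees with $\sigma_k$ off the supports of $v$ and $s$, so it is smooth.

On $B_k$, by~\ref{s1}, the vector $z=\nabla u_{k+1}$ satisfies $|(z_1,z_2)|\leq\frac14$ and $k-\frac14\leq z_3\leq k+\frac54$. By~\eqref{difference} we have $f_{k+1}(z)-f_k(z)=\Gamma[v]$. Hence~\eqref{active} and~\ref{s2} show that $f(z)=f_k(z)$ where $s<1$, and that $f(z)=f_{k+1}(z)$ where $s>0$. Thus $\sigma_{k+1}\in\partial f(\nabla u_{k+1})$. Moreover, on $B_k$,
\[
\dv\sigma_{k+1}=\Delta_yv+s_t+\dv_y\bigl(s\nabla H(\nabla_yv)\bigr),
\]
so the new pair is calibrated, by~\ref{s3}. Let $B_{k+1}$ be a ball on which~\ref{s4} holds. The listed properties follow directly.
\end{proof}

\section{Construction of the Lagrangian}

We must round the corners of $F$ with an error that decays at infinity as fast as we require. Fine approximation of this kind was studied by Azagra~\cite{Azagra}. We include a short proof of the case we use.

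\begin{lemma}\label{rounding}
Let $F\colon\R^n\to\R$ be convex, with $F(z)\to\infty$ as $|z|\to\infty$, and let $\omega\colon\R^n\to(0,\infty)$ be continuous. Then there is a real-analytic $G$ such that $D^2G>0$ and $|G-F|\leq\omega$ on $\R^n$.
\end{lemma}

\begin{proof}
We may assume that $\min F=0$. Choose a continuous function $\mu$ on $[0,\infty)$ with
\[
0<\mu(\tau)\leq\tfrac12e^{-\tau}\min\Bigl\{1,\min_{\{F\leq\tau\}}\omega\Bigr\},
\]
and put $\nu(\tau)=\int_\tau^\infty(\tau'-\tau)\mu(\tau')\,d\tau'$. Then $\nu''>0$, $-\frac12\leq\nu'<0$ and $0<\nu\circ F\leq\omega/2$.

For integers $j\geq0$, let $\varphi_j$ be the affine function tangent to $\tau+\nu(\tau)$ at $\tau=j$. It is increasing, so $\varphi_j\circ F$ is convex. We have $\varphi_j(j)>\varphi_l(j)$ for $l\neq j$, and
\[
\tau\leq\max\{\varphi_j(\tau),\varphi_{j+1}(\tau)\}\leq\tau+\nu(\tau)\quad\text{for }j\leq\tau\leq j+1 .
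\]
Mollifying $\varphi_j\circ F$ and adding a small positive multiple of $|z|^2$, we obtain a smooth $g_j$ with $D^2g_j>0$, as close as we wish to $\varphi_j\circ F$ on the compact set $\{F\leq j+1\}$. Let $M_j$ be a smooth convex function on $\R$, equal to $|\cdot|$ off a small interval about $0$, and define
\[
G_0=\tfrac12\bigl(g_j+g_{j+1}+M_j(g_j-g_{j+1})\bigr)\quad\text{on }\{j\leq F\leq j+1\}.
\]
If the errors and the intervals are small enough, then $|G_0-F|\leq\frac34\omega$, and near each $\{F=j\}$ the adjacent formulas both reduce to $g_j$. So $G_0$ is smooth. Its Hessian dominates a convex combination of $D^2g_j$ and $D^2g_{j+1}$, and is therefore positive definite.

By Whitney's theorem~\cite{Whitney}, a smooth function on $\R^n$ can be approximated by a real-analytic one, together with its derivatives of order at most two, to within any positive continuous function. Applying this to $G_0$ gives $G$.
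\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{cascade} with $B_0$ the unit ball. Let $r_k\leq2^{-k}$ be the radius of $B_k$, let $x_*$ be the point common to all the $B_k$, and put $\Omega=T(B_0)$. By~\ref{c3} and~\ref{c4}, $u_k$ converges uniformly and in $W^{1,2}$ to a function $u$, and $\sigma_k$ converges in $L^2$ to a field $\sigma$. Off $x_*$ both sequences are eventually constant, and the bound on the divergence passes to the limit. So $(u,\sigma)$ is a calibrated pair. Moreover,
\begin{equation}\label{shell}
\nabla u=\sigma=(0,0,k)\ \text{ on }B_k\setminus\tfrac12B_k,\qquad\partial_3u\geq k-\tfrac14\ \text{ on }B_k\setminus\{x_*\} .
\end{equation}

We next define barriers. Let $\psi_k\colon\R^3\to[0,1]$ be smooth, equal to $0$ on $\frac12B_k$ and to $1$ off a compact subset of $B_k$. Choose $0<\eta_k\leq r_k$ such that
\[
\eta_k|\nabla\psi_k|\leq\tfrac14,\qquad\eta_k|a_k\partial_1^2\psi_k+b_k\partial_2^2\psi_k|\leq1 .
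\]
By~\eqref{active} and~\eqref{shell}, for either choice of sign,
\[
u_k^\pm=u\pm\eta_k\psi_k,\qquad\sigma_k^\pm=\sigma\pm\eta_k(a_k\partial_1\psi_k,\,b_k\partial_2\psi_k,\,0)
\]
is a calibrated pair on $B_k$, with $|\nabla u_k^\pm|\geq k-1$.

Choose $0<\epsilon_k\leq1$ such that $20(n+1)\epsilon_k^{1/(2n)}\leq\eta_{k+1}$. There is a continuous $\omega\colon\R^n\to(0,1]$ with $\omega(z)\leq\epsilon_k$ whenever $|z|\geq k-11$, since only finitely many of these conditions concern any bounded set. Let $G$ be given by Lemma~\ref{rounding}, for this $\omega$ and the function $F$ of~\eqref{F}. Then $\bigl|G(z)-|z|^2/2\bigr|\leq2$. By the direct method and strict convexity, \eqref{problem} has exactly one minimizer $w$ in $u+W_0^{1,2}(\Omega)$.

We prove by induction on $k\geq0$ that
\begin{equation}\label{pinned}
|w-u|\leq\eta_k\psi_k+\eta_{k+1}\quad\text{almost everywhere on }T(B_k).
\end{equation}
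The pairs $(u_k^\pm,\sigma_k^\pm)$ satisfy~\ref{G1} and~\ref{G2} with $\epsilon=\epsilon_k$. So~\eqref{pinned} follows from Lemma~\ref{stable} once we know that $(w-u_k^+)_+$ and $(u_k^--w)_+$ lie in $W_0^{1,2}(T(B_k))$. Since $\psi_k\geq0$, both functions lie in $W_0^{1,2}(\Omega)$, which settles the case $k=0$. If $k\geq1$, the inductive hypothesis and~\ref{c1} give
\begin{equation}\label{close}
|w-u|\leq\eta_k\quad\text{almost everywhere on }T(B_k).
\end{equation}
So on $T(B_k)$ both functions vanish wherever $\psi_k=1$. They are therefore unchanged there on multiplication by a suitable cut-off in $(x_1,x_2,x_3)$ supported in $B_k$, and so belong to $W_0^{1,2}(T(B_k))$. This completes the induction.

The case $k=0$ shows that $w$ is bounded. Suppose that $w$ were Lipschitz near a point $(x_*,\bar x)$, where $\bar x\in(-1,1)^{n-3}$. Let $c_k$ be the centre of $B_k$, and consider the two points $\bigl(c_k\pm(0,0,\frac34r_k),\bar x\bigr)$. They are $\frac32r_k$ apart and tend to $(x_*,\bar x)$. By~\eqref{shell} and~\eqref{close}, for large $k$ the values of $w$ at these points differ by at least $\frac32kr_k-2r_k$. This is a contradiction. Hence the singular set of $w$ contains $\{x_*\}\times(-1,1)^{n-3}$.

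Finally, replace $G(z)$ by $c^2G(z/c)$ and $w$ by $cw$, where $c=\sqrt{\alpha/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prescribed}]
We use the function $F$ of~\eqref{F}, and may assume that $E\neq\emptyset$. Since $E$ is compact and nowhere dense, there is a sequence of distinct points of $O\setminus E$ whose set of accumulation points is exactly $E$. Surround them by balls $B^j$, $j\geq1$, of radius at most $2^{-j}$, with disjoint closures contained in $O\setminus E$.

Let $(u^j,\sigma^j)$ be the $j$th pair given by Lemma~\ref{cascade} for the ball $B^j$. It is supported in $B^j$, it satisfies $|\nabla u^j|\leq 2j$ and $|\sigma^j|\leq2j$, and $|\nabla u^j|=j$ on some ball. So $u=\sum_ju^j$ converges uniformly and in $W^{1,2}$, and $\sigma=\sum_j\sigma^j$ converges in $L^2$. Since the supports are disjoint, $(u,\sigma)$ is a calibrated pair on $O$. By Lemma~\ref{calibration}, $u$ is the only minimizer on $T(O)$ with its boundary values.

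Off $E$ the sum is locally finite, so $u$ is smooth there. Every neighbourhood of a point of $E$ contains infinitely many of the balls $B^j$, so $u$ is not Lipschitz on it.
\end{proof}

In the plane the calibration has a potential. We combine this with the classical two-dimensional device of comparing a solution with its tangent plane.

\begin{proof}[Proof of Theorem~\ref{plane}]
Let $u$ be a minimizer, and let $B$ be a disc whose closure lies in $\Omega$. Let $G_j$ be the convolution of $G$ with the Gaussian of variance $1/j$. Then $G_j$ is analytic, $D^2G_j>0$, and $G\leq G_j\leq G+o(1)(1+|z|^p)$. By convexity, with constants independent of $j$,
\begin{equation}\label{flux}
|\nabla G_j(z)|\leq C(1+|z|^{p-1}),\qquad z\cdot\nabla G_j(z)\geq c|z|^p-C .
\end{equation}
Take smooth functions on $\overline B$ converging to $u$ in $W^{1,p}(B)$, and let $w_j$ be the minimizers for $G_j$ with these boundary values. Smooth data on a disc satisfy the bounded slope condition, so each $w_j$ is Lipschitz~\cite[Chapter~1]{Giusti}, and hence analytic in $B$. The sequence is bounded in $W^{1,p}(B)$. By lower semicontinuity, a subsequence converges weakly to a minimizer $w$ for $G$ with the boundary values of $u$.

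We bound $\nabla w_j$ locally, uniformly in $j$. The field $\sigma=\nabla G_j(\nabla w_j)$ is divergence-free, so $(-\sigma_2,\sigma_1)=\nabla\Phi$ for an analytic function $\Phi$. Put $\Psi=(w_j,\Phi)$. Both components of $\Psi$ obey the maximum principle. For $\Phi$ this is because $(\nabla G_j)^{-1}(\sigma)$ is curl-free, which is an elliptic equation for $\Phi$ without lower-order terms.

Suppose that $B$ contains the disc of radius $2\rho$ about $x_0$. By~\eqref{flux}, $\int_B|D\Psi|$ is bounded independently of $j$. So on some circle about $x_0$ of radius between $\rho$ and $2\rho$ we have $|\Psi-\Psi(x_0)|\leq K$, where $K$ does not depend on $j$ or $x_0$. Write $z_0=\nabla w_j(x_0)$, $A=D\Psi(x_0)$ and
\[
\Theta(x)=\Psi(x)-\Psi(x_0)-A(x-x_0).
\]
We have $\det A=z_0\cdot\sigma(x_0)$, and the least singular value of $A$ is at least $\det A/|A|$. By~\eqref{flux} this exceeds $K/\rho$ once $|z_0|$ is larger than a constant independent of $j$ and $x_0$. Suppose that it is. Then on our circle $\Theta$ is homotopic to $-A(x-x_0)$ in $\R^2\setminus\{0\}$, and so has degree one.

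In particular $\Theta$ is not identically zero, so neither is its first component. The leading Taylor term of that component at $x_0$ is a homogeneous polynomial $P$ of degree $m\geq2$. With $M=D^2G_j(z_0)$, it satisfies $\dv(M\nabla P)=0$, and the leading term of the second component is the potential of the rotated field $M\nabla P$. After linear changes of variables this pair is the map $y\mapsto y^m$ of $\mathbb C$. Thus $x_0$ is an isolated zero of $\Theta$ of index $\pm m$. But
\[
\det D\Theta=(\nabla w_j-z_0)\cdot(\sigma-\sigma(x_0))\geq0 .
\]
So this index is $m$, and the rest of the disc contributes a non-negative degree. The total degree is at least two, which is a contradiction.

Hence $w$ is locally Lipschitz. Since $u$ and $w$ both minimize, $G$ is affine on the segment from $\nabla w(x)$ to $\nabla u(x)$ for almost every $x$. The slope of $G$ along this segment is locally bounded, because $\nabla w$ is. By the lower bound in~\eqref{growth}, $\nabla u$ is therefore locally bounded too.
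\end{proof}

\begin{thebibliography}{99}

\bibitem{Azagra} D. Azagra, \emph{Global and fine approximation of convex functions}, Proc. Lond. Math. Soc. (3) 107 (2013), 799--824.

\bibitem{BS} P. Bella and M. Sch\"affner, \emph{On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth}, Anal. PDE 13 (2020), 2241--2257.

\bibitem{BB} P. Bousquet and L. Brasco, \emph{Lipschitz regularity for orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. 36 (2020), 1989--2032.

\bibitem{BBJ} P. Bousquet, L. Brasco and V. Julin, \emph{Lipschitz regularity for local minimizers of some widely degenerate problems}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 16 (2016), 1235--1274.

\bibitem{CE} M. Chipot and L. C. Evans, \emph{Linearisation at infinity and Lipschitz estimates for certain problems in the calculus of variations}, Proc. Roy. Soc. Edinburgh Sect. A 102 (1986), 291--303.

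\bibitem{Clarke} F. Clarke, \emph{Continuity of solutions to a basic problem in the calculus of variations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 511--530.

\bibitem{CKOPW} M. Cs\"ornyei, B. Kirchheim, T. C. O'Neil, D. Preiss and S. Winter, \emph{Universal singular sets in the calculus of variations}, Arch. Ration. Mech. Anal. 190 (2008), 371--424.

\bibitem{DG} E. De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino (3) 3 (1957), 25--43.

\bibitem{FF} I. Fonseca and N. Fusco, \emph{Regularity results for anisotropic image segmentation models}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 24 (1997), 463--499.

\bibitem{FMM} I. Fonseca, J. Mal\'y and G. Mingione, \emph{Scalar minimizers with fractal singular sets}, Arch. Ration. Mech. Anal. 172 (2004), 295--307.

\bibitem{Giaquinta} M. Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987), 245--248.

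\bibitem{GG} M. Giaquinta and E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. 148 (1982), 31--46.

\bibitem{Giusti} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{Gmeineder} F. Gmeineder, \emph{The sharp ellipticity threshold for $\mathrm W^{1,1}$-regularity}, arXiv:2609.29826 (2026).

\bibitem{Gratwick} R. Gratwick, \emph{Singular sets and the Lavrentiev phenomenon}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015), 513--533.

\bibitem{Marcellini} P. Marcellini, \emph{Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations 90 (1991), 1--30.

\bibitem{Mooney} C. Mooney, \emph{Minimizers of convex functionals with small degeneracy set}, Calc. Var. Partial Differential Equations 59 (2020), Paper No. 74.

\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.

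\bibitem{SS} C. Scheven and T. Schmidt, \emph{Asymptotically regular problems II: partial Lipschitz continuity and a singular set of positive measure}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 8 (2009), 469--507.

\bibitem{SY} V. \v Sver\'ak and X. Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.

\bibitem{Whitney} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\end{thebibliography}
\end{document}
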